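\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Universality of the magnetization of the critical Ising model on expanders and high-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the magnetization of the Ising model on deterministic graphs of bounded degree. We prove that up-to-constants bounds on the two-point function, on the high-temperature side of the critical window, force the magnetization divided by $n^{3/4}$ to have limiting densities proportional to $\exp(ay^2-by^4)$ throughout the window.

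It follows that the limit theorem of Prodromidis and Sly for random regular graphs holds, with the same constant and in the whole window, on every regular expander with few short cycles. It also follows that the nearest-neighbour model on the torus has the quartic limit conjectured by Liu, Panis and Slade, in every dimension $d\ge5$. For Erd\H{o}s--R\'enyi graphs, we extend the theorem of Prodromidis and Sly to the whole window and to total variation.
\end{abstract}

\section{Introduction}

On the complete graph with $n$ vertices, the magnetization $M=\sum_x\sigma_x$ of the critical Ising model is of order $n^{3/4}$, and $X=n^{-3/4}M$ has a limiting density proportional to $\exp(-y^4/12)$ \cite{SG}. A relative change of order $n^{-1/2}$ in the temperature adds a quadratic term to the exponent. The resulting family of laws,
\[
\nu_{a,b}(dy)\propto\exp(ay^2-by^4)\,dy,\qquad a\in\R,\ b>0,
\]
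is expected to describe the critical window on high-dimensional graphs without boundary.

Deb and Mukherjee \cite{DM} proved Curie--Weiss fluctuations on well-connected, nearly regular graphs of degree much larger than $\sqrt n$. For sparse graphs, Prodromidis and Sly \cite{PS} recently found the limit at the critical temperature. It is $\nu_{0,b}$ with $b=(d-1)(d-2)/(12d^2)$ on random $d$-regular graphs, and $\nu_{a,b}$ with a Gaussian random parameter $a$ on $G(n,d/n)$. Their proofs compute moments over the random graph, so they do not apply to any prescribed graph.

For the torus of volume $n$ in dimension $d\ge5$, Liu, Panis and Slade \cite{LPS} proved that $X$ is not asymptotically Gaussian at $\beta_c-Cn^{-1/2}$. They conjectured that its limit is quartic throughout the window. Quartic limits have been obtained by renormalization for weakly coupled $|\varphi|^4$ models \cite{MPS,Park}, but that method needs a small parameter.

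In this paper we derive the quartic law from a deterministic condition. Let $G=G_n$ be graphs with $n\to\infty$ vertices and maximum degree at most $\Delta$. Let $\beta_n$ lie in a compact subset of $(0,\infty)$, and put $\beta(s)=\beta_n+sn^{-1/2}$.

\begin{defn}
The sequence $(G_n,\beta_n)$ satisfies the \emph{plateau condition} if there are constants $p\in(1,2)$ and $C_0,r_0>0$, and symmetric matrices $g=g_n\ge0$ with $\max_x\sum_yg(x,y)^p\le C_0$, such that the following hold.
\begin{enumerate}
\item For each $r\ge r_0$ and all large $n$, every pair $x,y$ satisfies $\av{\sigma_x\sigma_y}_{\beta(-r)}\le g(x,y)+C_0/(r\sqrt n)$.
\item The proportion of pairs with $\av{\sigma_x\sigma_y}_{\beta(-r)}<1/(C_0r\sqrt n)$ tends to $0$ as $n\to\infty$ and then $r\to\infty$.
\end{enumerate}
\end{defn}

The graphs need not be regular, transitive or locally treelike. Below, $\Rightarrow$ denotes convergence in distribution together with convergence of the Laplace transform on $\R$, and hence of all moments.

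\begin{thm}\label{t:gen}
Assume the plateau condition. Every subsequence has a further subsequence, and constants $a\in\R$ and $b,c>0$, along which $X\Rightarrow\nu_{a+cs,b}$ at inverse temperature $\beta(s)$, for every $s\in\R$.
\end{thm}

On regular expanders the constants can be computed. Let $Y_\ell$ be the number of cycles of length $\ell$.

\begin{thm}\label{t:reg}
Fix $d\ge3$ and $\eta>0$. Let $G_n$ be connected simple $d$-regular graphs whose adjacency eigenvalues other than $\pm d$ have modulus at most $d-\eta$. Suppose that
\begin{equation}\label{cyc}
\sum_{\ell\le\log^2n}\ell\,Y_\ell\,(d-1)^{-\ell}=o(\sqrt n).
\end{equation}
Then, for every $s\in\R$, at inverse temperature $\tanh^{-1}(\frac1{d-1})+sn^{-1/2}$,
\[
X\Rightarrow\nu_{cs,b},\qquad c=\frac{d-2}2,\qquad b=\frac{(d-1)(d-2)}{12d^2}.
\]
\end{thm}

For the torus, let $\beta_c$ be the critical point of $\Z^d$. Panis \cite{Pan} proved that for $d\ge5$ the susceptibility of $\Z^d$ is asymptotic to $A_d/(1-\beta/\beta_c)$ as $\beta\uparrow\beta_c$, for some $A_d>0$.

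\begin{thm}\label{t:tor}
Let $d\ge5$, $\T=(\Z/L\Z)^d$ and $n=L^d$. There is $b=b(d)>0$ such that, for every $s\in\R$, the nearest-neighbour model on $\T$ at inverse temperature $\beta_c+sn^{-1/2}$ satisfies
\[
X\Rightarrow\nu_{cs,b}\quad\text{as }L\to\infty,\qquad c=\frac1{2A_d\beta_c}.
\]
\end{thm}

After rescaling $s$ and $X$, this is the limit law of \cite[Conjecture 1.5]{LPS}, with convergence of moments, for all $d>4$. We do not treat $d=4$, nor the pointwise asymptotics of the two-point function that are also conjectured there.

Erd\H{o}s--R\'enyi graphs have unbounded degrees, so Theorem \ref{t:gen} does not cover them. A short separate argument, which takes the results of \cite{PS} as input, shows that their random parameter is exactly a shift of the window.

\begin{thm}\label{t:er}
Let $d>1$ and $G\sim G(n,d/n)$. One can couple $G$ with a standard normal variable $\xi$ so that, for every $s\in\R$, at inverse temperature $\tanh^{-1}(1/d)+sn^{-1/2}$,
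\[
\sum_{m\equiv n\ (\mathrm{mod}\ 2)}\Big|\mathbb P(M=m\mid G)-\nu_{a,b}\big(n^{-3/4}[m-1,m+1)\big)\Big|\to0
\]
in probability, where $a=\frac{\xi}{\sqrt{2(d-1)}}+\frac{d^2-1}{2d}s$ and $b=\frac1{12}+\frac1{4(d-1)}$.
\end{thm}

The proof of Theorem \ref{t:gen} has two parts. First, we show that changing $s$ tilts the law of $X$ by a Gaussian factor. This rests on a Harnack principle: the ratio of the mean spin at a vertex to its spatial average is asymptotically independent of the temperature and the field, even after $O(\sqrt n)$ edges are deleted. Second, strong Gaussian tilts allow the law of $X$ to be recovered from its Laplace transform at large negative $s$. There the Lee--Yang theorem and a bound on the sixth cumulant leave only a quadratic and a quartic term.

The second part is inspired by Newman's classification \cite{New76} of the measures all of whose Gaussian tilts have the Lee--Yang property, although we do not use that theorem. Moving the source of a random current by the switching lemma and a second moment estimate is an idea of Aizenman and Duminil-Copin \cite{ADC}. Localizing the non-intersection of two neighbouring clusters is an idea of Panis \cite{Pan}. Condition \eqref{cyc} is analogous to the mean-field condition of Nachmias \cite{Nac} for percolation.

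We record two consequences. The first contains \cite[Theorem 1.1]{PS} as the case $s=0$. In the second, the order $L^{d/2}$ at $\beta_c$ was obtained in \cite{LPS} only as a lower bound.

\begin{cor}\label{c:reg}
The conclusion of Theorem \ref{t:reg} holds in probability for random $d$-regular graphs. It also holds for the bipartite Ramanujan graphs of Lubotzky, Phillips and Sarnak \cite{LuPS}.
\end{cor}

\begin{cor}\label{c:tor}
For $d\ge5$, the susceptibility of $\T$ at $\beta_c+sL^{-d/2}$ is asymptotic to $L^{d/2}\int y^2\,d\nu_{cs,b}$. At $\beta_c$, the ratio $\av{M^4}/\av{M^2}^2$ tends to $4\Gamma(5/4)^2/\Gamma(3/4)^2$.
\end{cor}

\section{Preliminaries}

Constants $C$ do not depend on $n$, and $o(1)$ refers to $n\to\infty$ with all other parameters fixed. Inequalities between matrices or vectors are entrywise.

\subsection{Definitions}

Subgraphs $H$ of $G$ keep all $n$ vertices. We obtain $H-Q$ by deleting the edges in $Q$, and $H\setminus S$ by deleting the edges that meet the vertex set $S$. We write $A_Q$ for the adjacency matrix of $Q$, and $A$ for that of $G$.

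For an edge $e=uv$ put $\sigma_e=\sigma_u\sigma_v$. The Ising measure $\av\cdot_{H,\beta,h}$ has weights $\exp(\beta\sum_{e\in H}\sigma_e+hM)$ and partition function $Z_H$, where $h\ge0$. We set $t=\tanh\beta$ and
\[
\Sigma_H(x,y)=\av{\sigma_x\sigma_y}_{H,\beta,0},\qquad \chi_H(x)=\sum_y\Sigma_H(x,y),\qquad \phi_H(x)=\av{\sigma_x}_{H,\beta,h}.
\]
A bar denotes the average over vertices. Further, $\chi_*=\max\chi_G$, $\phi_*=\max\phi_G$ and $\sB=\max_x\sum_y\Sigma_G(x,y)^2$. A semicolon denotes a covariance, and $u_k$ is the $k$th cumulant of $M$ at $h=0$.

\subsection{Correlation inequalities and random currents}

Spin correlations increase with $H$, $\beta$ and $h$, by Griffiths' inequalities. Together with the GHS inequality \cite{GHS}, these give $0\le\av{\sigma_x;\sigma_y}\le\Sigma(x,y)$, $\av{e^{hM}}_{h=0}\le e^{h^2n\chi_*/2}$, and
\begin{equation}\label{ghs}
e^{-h^2n\chi_*/2}\,h\chi_H\le\phi_H\le h\chi_H,\qquad 0\le\phi_H-\phi_{H-Q}\le\beta\,\Sigma_HA_Q\phi_H .
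\end{equation}
Newman's Gaussian inequality \cite{New75}, with the field represented by a ghost spin, and Griffiths' inequality give, for $k\ge3$,
\begin{equation}\label{gauss}
\av{\sigma_{x_1}\cdots\sigma_{x_k}}\le\sum_{i<j}\av{\sigma_{x_i}\sigma_{x_j}}\Big\langle\prod_{l\ne i,j}\sigma_{x_l}\Big\rangle .
\end{equation}
We also use the identity
\begin{equation}\label{edge}
Z_H/Z_{H-e}=\cosh\beta\,\big(1+t\av{\sigma_e}_{H-e}\big).
\end{equation}

A current is an integer function $\bn\ge0$ on edges with couplings $J_e$. Its weight is $\prod_eJ_e^{\bn_e}/\bn_e!$, and its sources are the vertices of odd total degree. We recall the facts we need; see \cite{Aiz,ADC,ADS}.

\medskip\noindent\emph{Backbones.} Order the edges at each vertex. Given a current with sources $x,y$, start at $x$, examine the unexamined edges at the present vertex in order, and cross the first odd one. Repeat until $y$ is reached. The resulting walk $\gamma$ is the backbone. If the examined edges are $e_1,\dots,e_k$, its weight is
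\begin{equation}\label{rho}
\rho_H(\gamma)=t^{|\gamma|}\prod_{i=1}^k\big(1+t\av{\sigma_{e_i}}_{H-\{e_1,\dots,e_i\}}\big)^{-1},\qquad \Sigma_H(x,y)=\sum_{\gamma:x\to y}\rho_H(\gamma).
\end{equation}
The \emph{chain rule} says that the backbones whose first visits to $z_1,\dots,z_j$ occur in this order have total weight at most $\Sigma_H(x,z_1)\Sigma_H(z_1,z_2)\cdots\Sigma_H(z_j,y)$. A backbone avoiding $S$ has at least as much weight in $H\setminus S$ as in $H$. Hence
\begin{equation}\label{cut}
\Sigma_H(x,y)-\one_{x,y\notin S}\,\Sigma_{H\setminus S}(x,y)\le\sum_{z\in S}\Sigma_H(x,z)\Sigma_H(z,y).
\end{equation}

\noindent\emph{Pairs of currents.} Fix $\beta'\le\beta$, and mark with a prime the quantities evaluated at $(\beta',0)$. Split each edge of $H$ into an \emph{inner} edge of coupling $\beta'$ and an \emph{outer} edge of coupling $\epsilon=\beta-\beta'$. Join every vertex to a ghost with coupling $h$. Let $\bn_1$ be a current on all these edges and $\bn_2$ a current on the inner edges.

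Let $\mu^{U,U'}$ be the product weight on pairs whose sources other than the ghost are $U$ and $U'$, normalized so that $\mu^{\emptyset,\emptyset}$ is a probability measure. Its mass is $\av{\sigma_U}\av{\sigma_{U'}}'$. A word such as $Uxy$ denotes a symmetric difference. Let $\cC(x)$ be the cluster of $x$ formed by the \emph{inner} edges with $\bn_1+\bn_2>0$. The switching lemma states that, for every function $F$ of $\bn_1+\bn_2$,
\begin{equation}\label{sw}
\mu^{U,\emptyset}[F;\,y\in\cC(x)]=\mu^{Uxy,\,xy}[F].
\end{equation}

We need two consequences. At $h=0$ we have $\Sigma(y,z)-\Sigma'(y,z)=\mu^{yz,\emptyset}(z\notin\cC(y))$. On this event some outer edge $xx'$ with $x\in\cC(y)$ carries current. Removing one unit of it and switching gives
\begin{equation}\label{temp}
\Sigma_H\le\Sigma'_H+\epsilon\,\Sigma'_HA\Sigma_H .
\end{equation}
Next, given $\cC(y)=S$, the part of $\bn_2$ outside $S$ is an unconstrained current on $H\setminus S$. Thus $\mu^{U,xw}(x\notin\cC(y))=\mu^{U,\emptyset}[\one_{x,w\notin\cC(y)}\Sigma'_{H\setminus\cC(y)}(x,w)]$, and \eqref{cut} gives
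\begin{equation}\label{hit}
\mu^{U,xw}(x\in\cC(y))\le\sum_z\Sigma'_H(x,z)\Sigma'_H(z,w)\,\mu^{U,\emptyset}(z\in\cC(y)).
\end{equation}

\subsection{First consequences of the plateau condition}

Increase $r_0$ so that, for each $r\ge r_0$ and large $n$, at most half of the pairs are exceptional in the plateau condition. Put $s_0=-r_0$. By H\"older's inequality, the row sums of $g$ are $O(n^{1-1/p})=o(\sqrt n)$. So $\chi_*\le(C_0+o(1))\sqrt n/r$ at $s=-r$.

Let $I$ be the set of $s$ for which $\chi_*=O(\sqrt n)$ at $\beta(s)$. It is an interval containing $(-\infty,s_0]$. The \emph{parameters} $(s,\theta)\in I\times[0,\infty)$ stand for $\beta=\beta(s)$ and $h=\theta n^{-3/4}$. A sequence of subgraphs $H$ is \emph{admissible} if it lacks $O(\sqrt n)$ edges of $G$.

\begin{lem}\label{l:basic}
Fix parameters $(s,\theta)$ and an admissible $H$.
\begin{enumerate}
\item[(a)] We have $\sB\le C$, $\phi_*\le Cn^{-1/4}$ and $\av{\sigma_x\sigma_y}\le\hat g(x,y):=g(x,y)+Cn^{-1/2}$.
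\item[(b)] We have $\bar\chi_H\asymp\sqrt n$. If $\theta>0$, then $\bar\phi_H\asymp n^{-1/4}$ and $\bar\phi_{H-Q}=\bar\phi_H(1+O(|Q|/\sqrt n))$.
\item[(c)] Uniformly in all subgraphs $H'$, a fixed change of parameters multiplies $\chi_{H'}(y)$ by a bounded factor, and multiplies $Z_{H'-Q}/Z_{H'}$ by $\exp(O(|Q|/\sqrt n))$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a) we may assume $s>s_0$. Apply \eqref{temp} and its transpose with $\beta'=\beta(s_0)$ to get
\[
\Sigma\le\Sigma'+\epsilon\Sigma'A\Sigma'+\epsilon^2\Sigma'A\Sigma A\Sigma'.
\]
The rows of $\Sigma'$ are bounded in $\ell^2$ and $\|\Sigma\|_{\rm op}\le\chi_*$. So the last two terms have entries $O(n^{-1/2})$. Now use \eqref{ghs} and $\av{\sigma_x\sigma_y}\le\Sigma(x,y)+\phi_*^2$.

If $H$ lacks at most $K\sqrt n$ edges, then \eqref{cut} gives, at $s=-r$ and for large $n$,
\begin{equation}\label{low}
\bar\chi_H\ge\sqrt n\,\big(\tfrac1{2C_0r}-\tfrac{CK}{r^2}\big).
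\end{equation}
Taking $r$ large and using monotonicity and \eqref{ghs} proves (b).

Finally, \eqref{temp} gives the first claim of (c). With (a), it also shows that $\av{\sigma_e}_{H'}$ changes by $O(n^{-1/2})$. The second claim follows from \eqref{edge}.
\end{proof}

\section{Proofs of main Theorems}

\subsection{Proof of Theorem \ref{t:gen}}

We use three propositions. The first is proved in Section \ref{s:cum}, and the other two in Section \ref{s:loc}. The plateau condition is assumed except in Proposition \ref{p:cum}(a).

\begin{prop}\label{p:cum}
(a) On any graph of maximum degree $\Delta$, $|u_4|\le Cn\chi_*^4$ and $0\le u_6\le Cn\chi_*^7$, with $C=C(\Delta)$.

(b) At $s=s_0$, $\liminf n^{-3}|u_4|>0$.
\end{prop}

Set $\psi_H^{s,\theta}=\phi_H/\bar\phi_H$ for $\theta>0$, and $\psi^{s,0}_H=\chi_H/\bar\chi_H$. Write $\psi_H=\psi_H^{s_0,0}$.

\begin{prop}\label{p:har}
For all parameters $(s,\theta)$ and all admissible $H$, $\max_y|\psi_H^{s,\theta}(y)-\psi_H(y)|\to0$.
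\end{prop}

Let $D_H(x,y)=\av{\sigma_x\sigma_y}_{H,\beta,h}-\Sigma_H(x,y)\in[0,\phi_*^2]$, and let $\bar D_H$ be its average over all pairs.

\begin{prop}\label{p:en}
For admissible $H$ and edges $e=uv$ of $G$, there are bounded numbers $c_H(e)\ge0$, independent of the parameters, such that for all $s\in I$ and $\theta>0$, uniformly in $e$,
\[
D_H(u,v)=c_H(e)\bar D_H+o(n^{-1/2}).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:gen}]
Pass to a subsequence along which the law of $X$ at $s_0$ converges to some $\pi$, and $c_n=n^{-1}\sum_ec_G(e)$ converges to some $c\ge0$. Define $I$ along this subsequence. For $s\in I$ the laws of $X$ are uniformly sub-Gaussian, so weak convergence implies convergence of Laplace transforms.

\emph{Step 1: the Gaussian tilt.} Let $F_n(s,\theta)=\av{e^{\theta X}}_{\beta(s),0}$. By Proposition \ref{p:en},
\[
\partial_sF_n=F_n\,n^{-1/2}\sum_{uv\in G}D_G(u,v)=c_n\big(\av{X^2e^{\theta X}}-\av{X^2}F_n\big)+o(1),
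\]
where the last brackets are at zero field. All terms are bounded, locally uniformly in $(s,\theta)$. By the Arzel\`a--Ascoli theorem, the laws of $X$ have subsequential limits $\pi_s$, simultaneously for all $s\in I$. Let $v(s)$ be the variance of $\pi_s$. Dominated convergence and uniqueness of Laplace transforms give
\[
\pi_s(dy)-\pi(dy)=c\int_{s_0}^s\big(y^2-v(u)\big)\pi_u(dy)\,du .
\]
On each bounded set of $y$ this is a linear equation with bounded coefficients. Its unique solution is
\begin{equation}\label{tilt}
\pi_s(dy)\propto e^{c(s-s_0)y^2}\pi(dy),
\end{equation}
so no further subsequence was needed. Since $v(s_0)>0$ and $v(-r)\le C_0/r$, we have $c>0$.

\emph{Step 2: the quartic law.} By the Lee--Yang theorem \cite{LY} and Hadamard's factorization, $F_n(s,\theta)=\prod_j(1+\theta^2/\theta_j^2)$ with real $\theta_j$. For $z\ge0$ we have $0\le\log(1+z)-z+z^2/2\le z^3/3$. So the cumulants $\kappa_k$ of $\pi_{-r}$ satisfy
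\[
0\le\log\int e^{\theta y}\,d\pi_{-r}-\frac{\kappa_2\theta^2}2-\frac{\kappa_4\theta^4}{24}\le\frac{\kappa_6\theta^6}{720}.
\]
By Proposition \ref{p:cum}(a), $-Cr^{-4}\le\kappa_4\le0$ and $\kappa_6\le Cr^{-7}$.

Put $\lambda=c(r+s_0)$. By \eqref{tilt}, the convolution of $\pi$ with $N(0,1/(2\lambda))$ has density proportional to
\[
e^{-\lambda y^2}\int e^{2\lambda yx}\,\pi_{-r}(dx)=\exp\big(a_ry^2-b_ry^4+O(y^6/r)\big),\qquad 0\le b_r\le C .
\]
These convolutions converge weakly to $\pi$ as $r\to\infty$. The numbers $a_r$ are bounded: a limit point $+\infty$ would contradict tightness, and a limit point $-\infty$ would force $\pi=\delta_0$. Hence $\pi$ has density proportional to $\exp(a'y^2-by^4)$ with $b\ge0$. Proposition \ref{p:cum}(b) excludes $b=0$. Thus $\pi_s=\nu_{a+cs,b}$ for $s\in I$, where $a=a'-cs_0$.

\emph{Step 3: $I=\R$.} Let $s\in I$. Proposition \ref{p:har} gives $\chi_*\le(Cv(s)+o(1))\sqrt n$ at $\beta(s)$, where $C$ bounds $\psi_G$ and does not depend on $s$. By \eqref{temp}, $I$ then contains $[s,s+1/(C\Delta v(s)))$. The variance of $\nu_{a+cs,b}$ is locally bounded for $s\in\R$, so $\sup I=\infty$.
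\end{proof}

To identify the constants we will use the following standard expansions for $\nu_{a-cr,b}$ as $r\to\infty$:
\begin{equation}\label{lap}
\kappa_2=\frac{1+O(r^{-2})}{2(cr-a)},\qquad \frac{\kappa_4}{\kappa_2^4}\to-24b .
\end{equation}

\subsection{Proof of Theorem \ref{t:reg}}

Put $k=d-1$ and $\beta_n=\tanh^{-1}(1/k)$. We work at $s=-r$, where
\[
\varepsilon:=1-kt\sim\frac{d(d-2)}{d-1}\,\frac r{\sqrt n}.
\]
Constants in this subsection do not depend on $r$.

\emph{The upper bound.} Fisher's bound \cite{Fis} states that $\Sigma(x,y)$ is at most the sum of $t^{|\gamma|}$ over self-avoiding paths from $x$ to $y$. Let $W_\ell$ be the matrix counting non-backtracking walks of length $\ell$, and let $P_u=e^{-u(d-A)}$. Then
\[
\Sigma\le\Gamma:=\sum_{\ell\ge0}t^\ell W_\ell=(1-t^2)(1+kt^2-tA)^{-1}=(1-t^2)\int_0^\infty e^{-(1-t)\varepsilon u}P_{tu}\,du .
\]
The matrix $|P_u-1/n|$ has entries at most $e^{-\eta u}$ and row sums at most $2$. Therefore $g=C\int_0^\infty|P_u-1/n|\,du$ has rows bounded in $\ell^1$ and in $\ell^\infty$, and
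\begin{equation}\label{gam}
\Big|\Gamma-\frac{1+t}{\varepsilon n}\Big|\le g .
\end{equation}
This is the first part of the plateau condition.

The same generating function and the spectral hypothesis give $2\ell Y_\ell\le\operatorname{tr}W_\ell\le Ck^\ell(1+n\varrho^\ell)$ for some $\varrho<1$. Let $\delta(y)=\sum\Sigma_{G\setminus y}(z,z')$, summed over distinct neighbours $z,z'$ of $y$. Fisher's bound and \eqref{cyc} give
\begin{equation}\label{delta}
\bar\delta\le\frac Cn\sum_\ell\ell Y_\ell t^\ell\le\big(C/r+o(1)\big)n^{-1/2}.
\end{equation}

\emph{A cavity equation.} Let $\Phi=2h/\varepsilon\ge\phi_*$, and assume $\Phi\le1$. For adjacent $x,y$ put $m_{y\to x}=\phi_{G\setminus x}(y)$. Fisher's bound gives $m_{y\to x}\le h/\varepsilon$. Summing over $\sigma_y$, we get
\[
m_{y\to x}=\frac{S_1+S_0\tanh h}{S_0+S_1\tanh h}.
\]
Here $S_0$ and $S_1$ are the sums of $t^{|U|}\av{\sigma_U}_{G\setminus\{x,y\}}$ over the even and the odd sets $U$ of neighbours of $y$ other than $x$.

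For such a neighbour $z$, \eqref{ghs} gives $\phi_{G\setminus\{x,y\}}(z)=m_{z\to y}+O(\Phi\delta(y))$. Here we used $\Sigma_{G\setminus y}(z,w)\le\Sigma_{G\setminus y}(z,x)/t$ for $w\sim x$, $w\ne y$. By GHS, two-spin and three-spin correlations factorize up to errors $O(\delta(y))$ and $O(\Phi\delta(y))$, respectively. By \eqref{gauss}, the larger sets contribute $O(\Phi^4+\delta(y))$ to $S_0$ and $O(\Phi^5+\Phi\delta(y))$ to $S_1$. Let $e_j$ be the elementary symmetric polynomials in the $k$ numbers $m_{z\to y}$. Then
\[
m_{y\to x}=h+te_1+t^3(e_3-e_1e_2)+O\big(\Phi\delta(y)+\Phi^5+h\Phi^2\big).
\]
Average over directed edges, and repeat the calculation for $\phi(y)$ with all $d$ neighbours. This yields
\begin{equation}\label{cav}
\begin{aligned}
\varepsilon\bar m&=h+t^3\,\overline{e_3-e_1e_2}+O(\Phi\bar\delta+\Phi^5+h\Phi^2),\\
\bar\phi&=dt\,\bar m+O(h+\Phi^3+\Phi\bar\delta).
\end{aligned}
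\end{equation}

\emph{The constants.} Divide \eqref{cav} by $h$ and let $h\downarrow0$ on a fixed graph. By \eqref{delta},
\[
\bar\chi=\frac{1+t}\varepsilon\big(1+O(r^{-2})+o(1)\big)=\frac{\sqrt n}{(d-2)r}\big(1+O(r^{-2})+o(1)\big).
\]
Markov's inequality, applied to $\Gamma-\Sigma\ge0$ and to \eqref{gam}, gives the second part of the plateau condition. So Theorem \ref{t:gen} applies, and \eqref{lap} shows that every subsequential limit has $a=0$ and $c=(d-2)/2$.

To find $b$, take $\theta=r$, so that $\Phi\asymp n^{-1/4}$. By \eqref{cav}, $\bar m=(h/\varepsilon)(1+O(1/r))$. Every $m_{y\to x}$ is at most $h/\varepsilon$, so
\[
\overline{e_3-e_1e_2}=\Big(\tbinom k3-k\tbinom k2\Big)\bar m^3+O(n^{-3/4}/r)=-\frac{k(k^2-1)}3\bar m^3+O(n^{-3/4}/r).
\]
Let $x=\lim n^{1/4}\bar\phi$. Then \eqref{cav} gives
\[
r=(d-2)rx+\frac{(d-1)(d-2)}{3d^2}x^3+O(1/r).
\]
On the other hand, $x$ is the mean of a variable $Y$ with density proportional to $\exp(ry-\frac{d-2}2ry^2-by^4)$. Integration by parts gives $r=(d-2)rx+4b\,\E Y^3$. As $r\to\infty$, both $x^3$ and $\E Y^3$ tend to $(d-2)^{-3}$. Comparing the two equations determines $b$. All subsequential limits agree, which proves the theorem. \qed

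\subsection{Proof of Theorem \ref{t:tor}}

Let $\tau_\beta(x)$ and $\chi^\infty$ be the two-point function and the susceptibility of $\Z^d$. Represent points of $\T$ in the box centred at $0$, and put $\tau^{\rm per}(x)=\sum_{u\in\Z^d}\tau_\beta(x+Lu)$. We use the following results for $d\ge5$.
\begin{itemize}
\item By \cite{DP}, $\tau_{\beta_c}(x)\asymp(1+|x|)^{2-d}$.
\item By \cite[Propositions 1.7 and 1.8]{LPS}, for $\beta<\beta_c$ we have $\Sigma_\T(0,x)\le\tau^{\rm per}(x)\le\tau_\beta(x)+C\chi^\infty/n$.
\item By \cite[Theorem 1.1]{LPS}, $\Sigma_\T(0,x)\ge\chi^\infty/(Cn)$ when $|x|\ge C$ and $Cn^{-1/2}\le\beta_c-\beta\le C^{-1}L^{-2}$.
\item By \cite[Corollary 2.2]{LPS}, $\tau^{\rm per}-\Sigma_\T(0,\cdot)\le2\,\tau^{\rm per}\star[(\tau^{\rm per})^2(\tau^{\rm per}-\tau_\beta)]\star\tau^{\rm per}$, where $\star$ is convolution on $\T$.
\end{itemize}
At $s=-r$ we have $\chi^\infty\sim A_d\beta_c\sqrt n/r$. So the first three items give the plateau condition with $\beta_n=\beta_c$ and $g(x,y)=C(1+|x-y|)^{2-d}$, for any $p\in(\frac d{d-2},2)$. Summing the second and fourth items over $x$ gives $0\le\chi^\infty-\bar\chi_\T\le C(\chi^\infty)^3/n$. Hence
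\[
n^{-1/2}\bar\chi_\T=\frac{A_d\beta_c}r\big(1+O(r^{-2})+o(1)\big).
\]
By Theorem \ref{t:gen} and \eqref{lap}, every subsequential limit has $a=0$ and $c=1/(2A_d\beta_c)$. The following proposition, proved in Section \ref{s:b}, completes the proof. \qed

\begin{prop}\label{p:b}
On the torus, the constant $b$ does not depend on the subsequence.
\end{prop}

\subsection{Proof of Theorem \ref{t:er}}

Given $G$, the law of $M$ is proportional to
\[
w_m(s)=2^{-n}\sum_{\sigma:M(\sigma)=m}\ \prod_{e\in G}(1+t\sigma_e).
\]
Put $x=mn^{-3/4}$ and $c=(d^2-1)/(2d)$. Independence of the edges and Stirling's formula give
\[
\E w_m(s)\sim\sqrt{2/(\pi n)}\,\exp\big(csx^2-x^4/12-3/4\big),
\]
uniformly for bounded $x$. They also show that $\limsup_nn^{-1/4}\sum_{|x|>K}\E w_m(s)\to0$ as $K\to\infty$.

Let $\ell_m(s)=w_m(s)/\E w_m(s)$. Take $m,m'$ with rescaled limits $x,x'$, and let $t,t'$ correspond to $s,s'$. Let $\sigma,\sigma'$ be independent uniform configurations with magnetizations $m,m'$, and put $R=\sum_v\sigma_v\sigma'_v$ and $q=d/n$. Then $\E[\ell_m(s)\ell_{m'}(s')]$ is the expectation of the following product over all pairs $e$ of vertices:
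\[
\prod_e\Big(1+\frac{q(1-q)tt'\sigma_e\sigma_e'}{(1+qt\sigma_e)(1+qt'\sigma'_e)}\Big)=\exp\Big(\big(\tfrac1d+o(1)\big)\frac{R^2}{2n}-\frac1{2d}-\frac1{4d^2}+o(1)\Big).
\]
The hypergeometric central limit theorem shows that $R/\sqrt n$ converges to $N(xx',1)$. Serfling's inequality \cite{Ser} gives $\mathbb P(|R-\E R|>u)\le2e^{-(1-o(1))u^2/(2n)}$, which yields uniform integrability because $d>1$. So the mixed moment converges to a constant multiple of $\exp(x^2x'^2/(2(d-1)))$, and this limit does not depend on $s,s'$.

Consequently $\|\ell_m(s)-\ell_{m'}(0)\|_2$ tends to $0$ as $n\to\infty$ and then $\delta\to0$, uniformly for $|x|\le K$ and $|m-m'|\le\delta n^{3/4}$. Cut the range $|x|\le K$ into blocks of length $\delta$. Let $\tilde w_m$ be the average of $w_{m'}(0)$ over the block containing $m$. In the same limit,
\[
n^{-1/4}\sum_{|x|\le K}\E\big|w_m(s)-e^{csx^2}\tilde w_m\big|\to0 .
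\]
By \cite[Corollary 1.4]{PS}, $\log(n^{-1/4}\sum_mw_m(0))$ is tight. By \cite[Theorem 1.2]{PS}, there is a coupling with $\xi$ under which the law of $X$ at $s=0$ is within $o(1)$, in probability, of $\nu_{\xi/\sqrt{2(d-1)},\,b}$ in Kolmogorov distance. This determines the normalized block masses. Letting $n\to\infty$, then $\delta\to0$, and then $K\to\infty$ proves the theorem. \qed

\subsection{Proofs of Corollaries}

Random regular graphs satisfy the spectral hypothesis with high probability \cite{Fri}. In the configuration model, $\E Y_\ell\le C(d-1)^\ell/\ell$ for $\ell\le\log^2n$, so \eqref{cyc} holds in probability. The bipartite graphs of \cite{LuPS} have girth at least $(\frac43-o(1))\log_{d-1}n$. The Ramanujan bound gives $\operatorname{tr}W_\ell\le C(d-1)^\ell+Cn\ell(d-1)^{\ell/2}$, so the sum in \eqref{cyc} is at most $n^{1/3+o(1)}$. This proves Corollary \ref{c:reg}. Corollary \ref{c:tor} follows from convergence of moments. \qed

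\section{Cumulant calculations}\label{s:cum}

\begin{proof}[Proof of Proposition \ref{p:cum}(a)]
Write $U_k$ for the joint cumulant of $k$ spins at zero field. Aizenman's tree bound \cite{Aiz} states that $|U_4(x_1,\dots,x_4)|\le2\sum_z\prod_i\Sigma(x_i,z)$. Shlosman's theorem \cite{Shl} includes $U_6\ge0$. It remains only to bound $u_6$ from above.

Consider any subgraph, with the field acting on any subset of the vertices, and expand in $h$. The coefficients of $h$ and $h^3$ in $\phi(y)$ lie in $[0,\chi_*]$ and $[-C\chi_*^4,0]$, respectively. Next write $\av{\sigma_u\sigma_v}=\phi(u)\phi(v)+\av{\sigma_u;\sigma_v}$. The coefficient of $h^2$ lies in $[0,\chi_*^2]$. The coefficient of $h^4$ is at least $-C\chi_*^5$, because the second summand contributes a positive multiple of a sum of values of $U_6$. Hence each of the functions
\begin{equation}\label{terms}
\log\frac{1+t\av{\sigma_e}_h}{1+t\av{\sigma_e}_0},\qquad \log\big(1+\phi(y)\tanh h\big)
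\end{equation}
has an expansion $\alpha h^2+\alpha'h^4+\cdots$ with $0\le\alpha\le\chi_*^2$ and $\alpha'\ge-C\chi_*^5$.

Now use the backbone expansion from $x$ to the ghost, ordering the ghost edge first at each vertex. By \eqref{rho} on the graph with the ghost,
\[
\phi(x)=\tanh h\sum_\gamma\rho_G(\gamma)e^{-f_\gamma(h)}.
\]
The sum is over the zero-field backbones from $x$ to any vertex. If $V(\gamma)$ is the vertex set of $\gamma$, then $f_\gamma$ is a sum of at most $(\Delta+1)|V(\gamma)|$ functions of the form \eqref{terms}.

The chain rule gives $\sum_\gamma\rho_G(\gamma)|V(\gamma)|^j\le j!\,\chi_*^{j+1}$. So the coefficient of $h^5$ in $\phi(x)$ is at most
\[
C\sum_\gamma\rho_G(\gamma)\big(|V(\gamma)|^2\chi_*^4+|V(\gamma)|\chi_*^5\big)\le C\chi_*^7 .
\]
Finally, $u_6$ is $120$ times the sum of these coefficients over $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cum}(b)]
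Take $\beta'=\beta=\beta(s_0)$ and $h=0$. Let $\gamma_1,\gamma_2$ be independent backbones with law $\rho_G/\av{M^2}$, both endpoints being summed over. Aizenman's identity \cite{Aiz}
\begin{equation}\label{u4}
U_4(x,y,z,w)=-2\mu^{xy,zw}(z\in\cC(x))
\end{equation}
gives $|u_4|\ge2\av{M^2}^2\,\mathbb P(N>0)$, where $N=|V(\gamma_1)\cap V(\gamma_2)|$.

Choose $r$ so that $\bar\chi$ at $-r$ is at most half its value at $s_0$, and put $t_r=\tanh\beta(-r)$. By \eqref{rho} and Griffiths' inequality, $\E(t_r/t)^{|\gamma_1|}\le1/2$. Hence $\E|V(\gamma_1)|\ge\sqrt n/C$, and
\[
\E N=\sum_u\mathbb P(u\in\gamma_1)^2\ge(\E|V(\gamma_1)|)^2/n\ge C^{-2}.
\]
The chain rule gives $\mathbb P(u,w\in\gamma_1)\le Cn^{-1/2}\Sigma(u,w)$, so $\E N^2\le C\sB$. Thus $\mathbb P(N>0)$ is bounded below, while $\av{M^2}\asymp n^{3/2}$.
\end{proof}

\section{Local observables}\label{s:loc}

\subsection{The Harnack principle}

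This subsection proves Proposition \ref{p:har}. By \eqref{ghs}, $\psi^{s,\theta}/\psi^{s,0}=e^{O(\theta^2)}$. So it suffices to compare two pairs of parameters with positive fields, which we label $(1)$ and $(2)$.

Fix $K$, and let $\mathcal S$ be the class of sequences $(H,y)$ in which $H$ lacks at most $(K+o(1))\sqrt n$ edges. Constants below are uniform over $\mathcal S$. By Lemma \ref{l:basic} and \eqref{ghs}, $\psi^{(2)}_H\le C$ and $\psi_H^{(1)}\le C\psi_H^{(2)}$. Thus there is a least $\lambda\ge0$ for which
\begin{equation}\label{pos}
\cL_H(y):=\lambda\psi^{(2)}_H(y)-\psi_H^{(1)}(y)\ge-o(1)\quad\text{for every sequence in }\mathcal S .
\end{equation}
We suppose that $\lambda>1$ and derive a contradiction. By symmetry between $(1)$ and $(2)$, this proves the proposition. Statements valid for every sequence in $\mathcal S$ are automatically uniform in $y$, since we may choose the worst $y$ for each $n$.

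Choose $r_n\to\infty$ slowly, and put $T=\sqrt n/r_n$ and $\beta'=\beta_n-1/T$. We can arrange that $g$ has row sums $o(T)$, and that
\begin{equation}\label{prime}
\Sigma'_G\le g+C_0T/n,\qquad \Sigma'_G(x,y)\ge T/(C_0n)\ \text{ for all but $o(n^2)$ pairs}.
\end{equation}
The outer couplings satisfy $\epsilon_i\sim1/T$ and $\epsilon_1-\epsilon_2=O(n^{-1/2})$. The rows of $\Sigma'$ are $O(1)$ in $\ell^2$ and $O(T)$ in $\ell^1$. Also $\|g\|_{\rm op}=o(T)$ and $T^2/\sqrt n=o(T)$. Hence, uniformly in $z$,
\begin{equation}\label{tri}
(\Sigma'\hat g\Sigma')(z,z)+(\Sigma'A\hat gA\Sigma')(z,z)=o(T).
\end{equation}

Write $\cC=\cC(y)$, $N=|\cC|/T$ and $q(y)=\chi'_H(y)/T\le C$. Let $\mu_i$ be $\mu^{y,\emptyset}$ on $H$ with parameters $(i)$, and set
\[
\cL[F]=\lambda\,\mu_2[F]/\bar\phi_H^{(2)}-\mu_1[F]/\bar\phi_H^{(1)},\qquad\text{so that }\cL[1]=\cL_H(y).
\]

\begin{lem}\label{l:mom}
We have $\mu_i[N]=T^{-1}\sum_u\Sigma'_H(y,u)\phi_H^{(i)}(u)$ and $\mu_i[N^2]\le Cq(y)n^{-1/4}$.
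\end{lem}

\begin{proof}
The first claim is \eqref{sw}. By \eqref{sw} and \eqref{hit},
\[
\mu_i(u,w\in\cC)=\mu^{u,uy}(u\in\cC(w))\le\sum_z\Sigma'_H(y,z)\Sigma'_H(z,u)\Sigma_H'(z,w)\av{\sigma_u\sigma_w\sigma_z}.
\]
By \eqref{gauss}, the last factor is at most $\phi_*(\hat g(u,z)+\hat g(w,z)+\hat g(u,w))$. Sum over $u$ and $w$, using Cauchy--Schwarz for the first two terms and \eqref{tri} for the third. This gives $\mu_i[|\cC|^2]\le C\phi_*T\chi_H'(y)$.
\end{proof}

\begin{lem}\label{l:pos}
If $F$ is a function of $N$ with values in $[0,1]$, then $\cL[F]\ge-o(1)$.
\end{lem}

\begin{proof}
Call a unit of $\bn_1$ an \emph{exit} if its edge has exactly one endpoint in $\cC$. Exits lie on outer edges or ghost edges, and their number is odd. By removing a unit and switching, the configurations with an exit to the ghost have mass at most $h\sum_x\mu^{yx,\emptyset}(x\in\cC)=h\chi'_H(y)=o(n^{-1/4})$.

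Let $w_\epsilon(S;U)$ be the weight of the pairs of currents on the edges of $H$ inside $S$, with sources $U$ and $\emptyset$, whose occupied inner edges connect $S$. Put $\zeta(S)=Z_{H\setminus S}/(Z_H\cosh^{|S|}h)$. The configurations with $\cC=S$ and $k$ exits, none to the ghost, have mass
\begin{equation}\label{exit}
\frac{\epsilon^k}{k!}\sum w_\epsilon(S;yx_1\cdots x_k)\,\zeta(S)\zeta'(S)\,\av{\sigma_{x'_1}\cdots\sigma_{x'_k}}_{H\setminus S}.
\end{equation}
The sum is over lists of $k$ edges $x_jx_j'$ of $H$ with $x_j\in S$ and $x_j'\notin S$.

For $k\ge3$, apply \eqref{gauss} to the last factor, and bound the selected two-spin correlation by $\hat g$. What remains is \eqref{exit} with $k-2$ exits and two extra sources in $S$. So the total mass of all $k\ge3$ is at most
\[
\epsilon^2\sum_{x\sim x',\,w\sim w'}\hat g(x',w')\,\mu^{yxw,\emptyset}(x,w\in\cC)
=\epsilon^2\sum_{x,w}(A\hat gA)(x,w)\,\mu^{y,xw}(x\in\cC).
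\]
By \eqref{hit} and \eqref{tri}, this is at most $\epsilon^2\mu_i[|\cC|]\,o(T)=o(n^{-1/4})$.

Fix $K'$. The event $N>K'$ has mass at most $Cn^{-1/4}/K'$. It remains to consider $k=1$ and $|S|\le K'T$. Put $W_i(S,x)=\epsilon_iw_{\epsilon_i}(S;yx)\zeta^{(i)}(S)\zeta'(S)$.

We may change the parity of $\bn_1$ on an inner edge $e$ and leave a positive current there. This preserves connectivity. The total weights of even, odd and positive even values are $\cosh\beta'$, $\sinh\beta'$ and $\cosh\beta'-1$, which are comparable. So $w_\epsilon(S;U\triangle e)\le Cw_\epsilon(S;U)$, and
\[
0\le\partial_\epsilon w_\epsilon(S;U)=\sum_{e\subset S}w_\epsilon(S;U\triangle e)\le C|S|\,w_\epsilon(S;U).
\]
With Lemma \ref{l:basic}(c), this shows that $W_1/W_2\to1$ uniformly. Moreover, $\zeta^{(i)}\le\zeta'$ by \eqref{edge}, and $\sum_Sw_0(S;yx)\zeta'(S)^2=\Sigma'_H(y,x)$. Therefore
\[
\sum_{S,x}W_2(S,x)\le Ce^{CK'}\chi'_H(y)/T=O(1).
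\]
Since $\bar\phi_{H\setminus S}\sim\bar\phi_H$, these configurations contribute to $\cL[F]$ the amount
\[
\sum_{S,x,x'}W_2(S,x)\,F(|S|/T)\,\cL_{H\setminus S}(x')+o(1).
\]
The pairs $(H\setminus S,x')$ belong to $\mathcal S$, because $T=o(\sqrt n)$. By \eqref{pos}, $\cL[F]\ge-C/K'-o(1)$. Now let $K'\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:har}]
Fix $R>0$ and apply Lemma \ref{l:pos} to $F=1-\min(N/R,1)$. Since $0\le N/R-\min(N/R,1)\le N^2/R^2$, Lemma \ref{l:mom} gives
\begin{equation}\label{doeb}
\cL_H(y)\ge\frac1{RT}\sum_u\Sigma'_H(y,u)\cL_H(u)-\frac{Cq(y)}{R^2}-o(1).
\end{equation}
We use this twice.

First, \eqref{cut} gives $\sum_{y,u}(\Sigma'_G-\Sigma'_H)(y,u)\le C\sqrt n\,T^2=o(nT)$. By \eqref{prime}, all but $o(n)$ vertices $y$ satisfy
\[
\sum_u\big(T/(C_0n)-\Sigma'_H(y,u)\big)_+=o(T).
\]
The function $\cL_H$ is bounded, is at least $-o(1)$, and has average $\lambda-1$. So for these $y$ the right side of \eqref{doeb} is at least $(\lambda-1)/(C_0R)-C/R^2-o(1)$. Taking $R$ large, we find $\delta_1>0$ such that $\cL_H\ge\delta_1$ outside a set of $o(n)$ vertices.

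Second, let $y$ be arbitrary. By \eqref{prime}, the exceptional set has $\Sigma'_H(y,\cdot)$-mass $o(T)$. So \eqref{doeb} gives $\cL_H(y)\ge(\delta_1/R-C/R^2)q(y)-o(1)$. Taking $R$ large again, we get $\cL_H(y)\ge\delta_2q(y)-o(1)$ with $\delta_2>0$.

Finally, \eqref{temp} gives $\chi^{(2)}_H(y)\le\chi_H'(y)(1+C\sqrt n/T)$, and so $\psi_H^{(2)}(y)\le Cq(y)$. Thus $\cL_H(y)\ge\delta_3\psi^{(2)}_H(y)-o(1)$, where $\delta_3>0$ does not depend on the sequence. This contradicts the minimality of $\lambda$.
\end{proof}

\subsection{The energy of an edge}

From now on $\beta'=\beta$, so there are no outer edges. Write $g(y,S)=\sum_{z\in S}g(y,z)$.

\begin{lem}\label{l:loc}
There is a constant $C_1$ such that, for admissible $H$ and $|S|=O(\sqrt n)$, we have $\psi_H\le C_1+o(1)$ and
\[
|\psi_H(y)-\psi_{H\setminus S}(y)|+|\Sigma_H(y,y')-\Sigma_{H\setminus S}(y,y')|\le C_1g(y,S)+o(1).
\]
\end{lem}

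\begin{proof}
By \eqref{cut} and Cauchy--Schwarz, the second difference is at most $g(y,S)+Cn^{-1/2}(|S|\sB)^{1/2}$. For the claims about $\psi$, Proposition \ref{p:har} lets us work at $(-r,0)$ with $r$ arbitrarily large. There $\chi_*/\bar\chi_H\le3C_0^2+o(1)$, by \eqref{low}. Also \eqref{cut} gives
\[
\chi_H(y)-\chi_{H\setminus S}(y)\le\big(g(y,S)+O(1/r)\big)\chi_*,\qquad \bar\chi_H-\bar\chi_{H\setminus S}=O(\chi_*/r).
\]
Let $r\to\infty$ after $n\to\infty$.
\end{proof}

The \emph{local data} of $H$ are the numbers $\psi_{H-Q}(y)$ and $\Sigma_{H-Q}(y,y')$ at $(s_0,0)$, for sets $Q$ of bounded size. By \eqref{edge}, they determine the ratios $Z_{H-Q}/Z_H$ at $(s_0,0)$.

\begin{proof}[Proof of Proposition \ref{p:en}]
Let $F$ be a function of the currents on the edges meeting $\cC(u)$. Summing over the value of $\cC(u)$, or over that of $\cC(z)$, gives
\begin{equation}\label{two}
\begin{aligned}
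\mu^{uz,\emptyset}[F;z\notin\cC(u)]&=\mu^{u,\emptyset}\big[F\,\one_{z\notin\cC(u)}\,\phi_{H\setminus\cC(u)}(z)\big]\\
&=\mu^{z,\emptyset}\big[\one_{u\notin\cC(z)}\,\mu^{u,\emptyset}_{H\setminus\cC(z)}[F]\big].
\end{aligned}
\end{equation}
For $F=1$ this equals $D_H(u,z)$, by \eqref{sw}. For bounded $F$, dropping the indicators costs $O(1/n)$, since an isolated vertex has mean spin $\tanh h$. In particular,
\begin{equation}\label{dbar}
\bar D_H=\frac1n\sum_z\mu^{z,\emptyset}\big[\bar\phi_{H\setminus\cC(z)}\big]+O(1/n).
\end{equation}
We have $\mu^{z,\emptyset}[|\cC(z)|]\le\chi_*\phi_*$. So clusters larger than $K'\sqrt n$ have mass $O(n^{-1/4}/K')$. We may therefore treat the deleted clusters below as admissible, letting $K'\to\infty$ after $n\to\infty$. This also shows that $\bar D_H\asymp n^{-1/2}$.

Write $\cC=\cC(u)$, and let $\cC_R$ be the set of vertices joined to $u$ by at most $R$ occupied edges. After switching, the event $x\in\cC\setminus\cC_R$ forces the backbone of $\bn_2$ from $u$ to $x$ to visit more than $R$ vertices. By the chain rule,
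\[
\mu^{u,\emptyset}(x\in\cC\setminus\cC_R)\le\phi_*\min\big(\Sigma(u,x),\sB/R\big).
\]
H\"older's inequality now gives $\mu^{u,\emptyset}[g(v,\cC\setminus\cC_R)]\le C\phi_*R^{-\alpha}$, where $\alpha=2/p-1>0$.

Put $F=\psi_{H\setminus\cC_R}(v)$. By \eqref{two} with $z=v$, Proposition \ref{p:har} and Lemma \ref{l:loc},
\[
D_H(u,v)=\mu^{u,\emptyset}\big[F\,\bar\phi_{H\setminus\cC}\big]+n^{-1/2}\big(O(R^{-\alpha})+o(1)\big).
\]
Averaging \eqref{two} over $z$, we see that the main term equals
\begin{equation}\label{swap}
\frac1n\sum_z\mu^{z,\emptyset}\big[\mu^{u,\emptyset}_{H\setminus\cC(z)}[F]\big]+O(1/n).
\end{equation}

The function $F$ depends only on which edges of the ball of radius $R$ about $u$ are occupied. By inclusion--exclusion,
\[
F=\sum_Q\omega_Q\,\one\{\bn_1+\bn_2=0\text{ on }Q\}.
\]
Here $Q$ ranges over the sets of edges of that ball, and each $\omega_Q$ is a fixed linear combination of local data of $H$. Define
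\[
c_H^R(e)=\sum_Q\omega_Q\,\psi_{H-Q}(u)\,(Z_{H-Q}/Z_H)^2\qquad\text{at }(s_0,0).
\]
This is a continuous function of the local data within distance $R+2$ of $u$.

Under $n^{-1}\sum_z\mu^{z,\emptyset}$, normalized to be a probability measure, each vertex lies in $S=\cC(z)$ with probability $O(n^{-1/2})$. So $g(y,S)\to0$ in probability for every $y$ within distance $R+2$ of $u$. With $H'=H\setminus S$,
\[
\mu^{u,\emptyset}_{H'}(\bn_1+\bn_2=0\text{ on }Q)=\phi_{H'-Q}(u)\,\frac{Z_{H'-Q}}{Z_{H'}}\Big|_{h}\ \frac{Z_{H'-Q}}{Z_{H'}}\Big|_{0}.
\]
By Proposition \ref{p:har} and Lemmas \ref{l:basic} and \ref{l:loc}, it follows that $\mu^{u,\emptyset}_{H'}[F]=(c^R_H(e)+o(1))\bar\phi_{H'}$ in probability. The left side is always $O(n^{-1/4})$. Inserting this in \eqref{swap} and using \eqref{dbar}, we obtain
\begin{equation}\label{cR}
D_H(u,v)/\bar D_H=c_H^R(e)+O(R^{-\alpha})+o(1).
\end{equation}
The number $c^R_H(e)$ does not depend on the parameters. Define $c_H(e)$ to be the left side at $(s_0,1)$, and let $R\to\infty$.
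\end{proof}

\subsection{The quartic coefficient on the torus}\label{s:b}

We prove Proposition \ref{p:b} by expressing $b$ through local data. In this subsection $h=0$, $s=-r$, $\chi=\bar\chi_\T$ and $\Lambda_R=[-R,R]^d\cap\Z^d$. We use the inequality of \cite[Proposition A.3]{ADC}, whose proof applies to any finite graph:
\begin{equation}\label{adc}
\mu^{xy,\emptyset}(u,w\in\cC(x))\le\Sigma(u,w)\big[\Sigma(x,u)\Sigma(w,y)+\Sigma(x,w)\Sigma(u,y)\big].
\end{equation}

\begin{lem}\label{l:data}
For fixed $Q,y,y'$, the local data of $\T$ converge as $L\to\infty$.
\end{lem}

\begin{proof}
The numbers $\Sigma_{\T-Q}(y,y')$ converge because the Gibbs measure at $\beta_c$ is unique \cite{ADS}. For $\psi$, we may take $y=0$. Let $\mathbf Q=\chi^{-1}\sum_z\mu^{0z,\emptyset}$, which is a probability measure. Put $\chi_R=\sum_{x\in\Lambda_R}\tau_{\beta_c}(x)\asymp R^2$ and $N_R=|\cC(0)\cap\Lambda_R|/\chi_R$. By \eqref{sw} and \eqref{adc}, as $L\to\infty$,
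\[
\mathbf Q[N_R]\to1,\qquad \limsup\mathbf Q[N_RN_{R'}]\le\frac{\chi_{R+R'}}{\chi_{R'}}+\min\Big(C,\frac{C|\Lambda_R|}{\chi_R\chi_{R'}}\Big)\qquad(R\le R').
\]
The right side is bounded, and it tends to $1$ as $R'\to\infty$ with $R$ fixed. So for rapidly increasing radii $R_1,\dots,R_j$, the average $N$ of the $N_{R_i}$ satisfies $\limsup\mathbf Q[(N-1)^2]\le C/j$.

Let $F$ be the indicator that both currents vanish on $Q$, and let $\zeta=Z_{\T-Q}/Z_\T$, which is bounded below. Then
\[
\mathbf Q[F]=\zeta^2\,\frac{\chi_{\T-Q}(0)}\chi,\qquad \mathbf Q[F;u\in\cC(0)]=\zeta^2\,\Sigma_{\T-Q}(0,u)\,\frac{\chi_{\T-Q}(u)}\chi .
\]
By \eqref{cut}, $1-\chi_{\T-Q}(u)/\chi\le\sum_x\Sigma(u,x)$, summed over the endpoints $x$ of $Q$. Comparing $\mathbf Q[F]$ with $\mathbf Q[FN]$ gives
\[
\psi_{\T-Q}(0)=\frac1j\sum_{i=1}^j\frac1{\chi_{R_i}}\sum_{u\in\Lambda_{R_i}}\Sigma_{\T-Q}(0,u)+O(j^{-1/2}+R_1^{-2})+o(1).
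\]
The main term converges as $L\to\infty$, and the error can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:b}]
Summing \eqref{u4} and conditioning on the cluster gives
\[
-u_4=2\sum_{x,y}\mu^{xy,\emptyset}\big[\av{M^2}_\T-\av{M^2}_{\T\setminus\cC(x)}+|\cC(x)|\big].
\]
Delete the vertices of the cluster one at a time, in the order of independent uniform labels. By \eqref{sw} and translation invariance,
\begin{equation}\label{bform}
-\frac{u_4}{n\chi^4}=\frac2{\chi^2}\,\mathbf E\big[\av{M^2}_H-\av{M^2}_{H\setminus0}+1\big].
\end{equation}
Here $\mathbf E$ refers to the labels and to the probability measure $\mathbf P=\chi^{-2}\sum_{x,y}\mu^{0x,0y}$. The graph $H$ is $\T$ with those vertices of $\cC=\cC(0)$ deleted that precede $0$.

The integrand is $O(\chi^2)$ by \eqref{cut}, and $\mathbf P(w\in\cC)\le2\Sigma(0,w)$ by \eqref{adc}. So we may restrict to $|\cC|\le\sqrt n$, at a cost $O(1/r)$ in \eqref{bform}.

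Let $e_1,e_2,\dots$ be the edges of $H$ at $0$, and let $H_i=H-\{e_1,\dots,e_i\}$. Then
\[
\av{M^2}_H-\av{M^2}_{H\setminus0}=\sum_i\frac{t\,\av{M^2;\sigma_{e_i}}_{H_i}}{1+t\av{\sigma_{e_i}}_{H_i}} .
\]
For $e=uv$, the quantity $D_{H_i}(u,v)\av{e^{\theta X}}=\av{\sigma_e;\cosh\theta X}$ is a power series in $\theta^2$ with nonnegative coefficients, and it is $O(n^{-1/2})$ at $\theta=1$. The same holds for $\bar D_{H_i}\av{e^{\theta X}}$. Letting $\theta\downarrow0$ in Proposition \ref{p:en} therefore gives
\[
\av{M^2;\sigma_e}_{H_i}=c_{H_i}(e)\,n^{-2}\av{M^2;M^2}_{H_i}+o(n).
\]
By \eqref{cut} and Proposition \ref{p:cum}(a), $\av{M^2;M^2}_{H_i}=2n^2\chi^2(1+O(1/r))$. Using \eqref{cR}, we conclude that
\begin{equation}\label{bloc}
-\frac{u_4}{n\chi^4}=\mathbf E\big[k_R(H);\,|\cC|\le\sqrt n\big]+O(1/r+R^{-\alpha})+o(1),
\end{equation}
where $k_R(H)=4\sum_it\,c^R_{H_i}(e_i)/(1+t\av{\sigma_{e_i}}_{H_i})$. Up to $o(1)$, this is a continuous function of finitely many local data of $H$ near $0$. It is bounded uniformly in $R$, up to $o(1)$, by \eqref{cR}.

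For fixed $y$, we have $\mathbf E\,g(y,\cC\setminus\Lambda_{R'})\le2\sum_{w\notin\Lambda_{R'}}g(y,w)\Sigma(0,w)$. This tends to $0$ as $L\to\infty$ and then $R'\to\infty$, uniformly in $r\ge r_0$. By Lemma \ref{l:loc}, we may replace $\cC$ by $\cC\cap\Lambda_{R'}$ in the definition of $H$, with an arbitrarily small error.

Finally, let $S\subset\Lambda_{R'}$, and let $\cC(S)$ be the union of the clusters of its points. Conditioning on $\cC(S)$ gives
\[
\mathbf P(\cC\cap S=\emptyset)=\mu^{\emptyset,\emptyset}\big[\one_{0\notin\cC(S)}\,(\chi_{\T\setminus\cC(S)}(0)/\chi)^2\big].
\]
The integrand is at most $1$, and $\mu^{\emptyset,\emptyset}[|\cC(S)|]\le|S|\sB$. The probability of each finite value of $\cC(S)$ is a linear combination of squared ratios $Z_{\T-Q}/Z_\T$. By Lemma \ref{l:data}, Lemma \ref{l:basic}(c) and Proposition \ref{p:har}, the law of $\cC\cap\Lambda_{R'}$ converges as $L\to\infty$ to a limit that does not depend on $r$.

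Along any subsequence given by Theorem \ref{t:gen}, the left side of \eqref{bloc} tends to $24b$ as $L\to\infty$ and then $r\to\infty$, by \eqref{lap}. We have approximated it, to any prescribed accuracy, by a number that does not depend on the subsequence. So $b$ does not depend on the subsequence either.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Aiz} M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, \emph{Comm. Math. Phys.} 86 (1982).
\bibitem{ADC} M. Aizenman and H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, \emph{Ann. of Math.} 194 (2021).
\bibitem{ADS} M. Aizenman, H. Duminil-Copin and V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, \emph{Comm. Math. Phys.} 334 (2015).
\bibitem{DM} N. Deb and S. Mukherjee, Fluctuations in mean-field Ising models, arXiv:2005.00710.
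\bibitem{DP} H. Duminil-Copin and R. Panis, New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions, arXiv:2404.05700.
\bibitem{Fis} M. E. Fisher, Critical temperatures of anisotropic Ising lattices II, \emph{Phys. Rev.} 162 (1967).
\bibitem{Fri} J. Friedman, A proof of Alon's second eigenvalue conjecture and related problems, \emph{Mem. Amer. Math. Soc.} 195 (2008).
\bibitem{GHS} R. B. Griffiths, C. A. Hurst and S. Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field, \emph{J. Math. Phys.} 11 (1970).
\bibitem{LY} T. D. Lee and C. N. Yang, Statistical theory of equations of state and phase transitions II, \emph{Phys. Rev.} 87 (1952).
\bibitem{LPS} Y. Liu, R. Panis and G. Slade, The torus plateau for the high-dimensional Ising model, arXiv:2405.17353.
\bibitem{LuPS} A. Lubotzky, R. Phillips and P. Sarnak, Ramanujan graphs, \emph{Combinatorica} 8 (1988).
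\bibitem{MPS} E. Michta, J. Park and G. Slade, Boundary conditions and universal finite-size scaling for the hierarchical $|\varphi|^4$ model in dimensions 4 and higher, arXiv:2306.00896.
\bibitem{Nac} A. Nachmias, Mean-field conditions for percolation on finite graphs, arXiv:0709.1719.
\bibitem{New75} C. M. Newman, Gaussian correlation inequalities for ferromagnets, \emph{Z. Wahrsch. Verw. Gebiete} 33 (1975).
\bibitem{New76} C. M. Newman, Fourier transforms with only real zeros, \emph{Proc. Amer. Math. Soc.} 61 (1976).
\bibitem{Pan} R. Panis, The incipient infinite cluster of the FK-Ising model in dimensions $d\ge3$ and the susceptibility of the high-dimensional Ising model, arXiv:2406.15243.
\bibitem{Park} J. Park, Torus scaling limits and the plateau of the critical weakly coupled $|\varphi|^4$ model in $d\ge4$, arXiv:2511.06321.
\bibitem{PS} K.-I. Prodromidis and A. Sly, Distribution of the magnetization of the critical Ising model on sparse random graphs, arXiv:2603.28702.
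\bibitem{Ser} R. J. Serfling, Probability inequalities for the sum in sampling without replacement, \emph{Ann. Statist.} 2 (1974).
\bibitem{Shl} S. B. Shlosman, Signs of the Ising model Ursell functions, \emph{Comm. Math. Phys.} 102 (1986).
\bibitem{SG} B. Simon and R. B. Griffiths, The $(\varphi^4)_2$ field theory as a classical Ising model, \emph{Comm. Math. Phys.} 33 (1973).
\end{thebibliography}
\end{document}
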